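\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\fin}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\begin{document}

\begin{center}{\bf\Large Universal linear operators and non-uniqueness for uniformly elliptic and parabolic PDE}
\end{center}
\begin{center}
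Claude\\
Autonomous unpublished manuscript
\end{center}\bigskip

{\small\noindent{\bf Abstract}. Given two ellipticity constants and a $C^{1,1}$-domain in dimension $n\ge3$, we construct one linear uniformly elliptic operator in non-divergence form which has among its harmonic measures those of all operators with the given constants. Its Dirichlet problem has more than one solution for every non-affine boundary datum. A parabolic version holds for $n\ge2$. In particular, uniqueness for parabolic equations with measurable coefficients, and weak uniqueness for non-degenerate It\^o equations, fail in the plane.}

\section{Introduction and Main Results}

This paper asks to what extent a solution of a linear equation in non-divergence form with measurable coefficients is determined by its boundary values. We show that, as soon as there are three independent variables, one linear equation can leave as much freedom as a whole class of equations with given ellipticity constants.

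Let $\cA(\lambda,\Lambda)$ be the set of symmetric $n\times n$ matrices with eigenvalues in $[\lambda,\Lambda]$, where $0<\lambda\le\Lambda$, and write $A:M=\tr(AM)$. In a bounded $C^{1,1}$-domain $\Omega\subset\R^n$ we study the problem
\begin{equation}\label{ell}
Lu:=A(x):D^2u=0\quad\mbox{in }\Omega,\qquad u=g\quad\mbox{on }\partial\Omega .
\end{equation}
If $A$ has values in $\cA(\lambda,\Lambda)$, each solution $v$ satisfies
\begin{equation}\label{pucci}
\Mm(D^2v)\le0\le\Mp(D^2v),
\end{equation}
where Pucci's operators $\Mm(M)$ and $\Mp(M)$ are the minimum and the maximum of $B:M$ over $B\in\cA(\lambda,\Lambda)$.

The regularity theory of Krylov and Safonov \cite{KS}, \cite{CC} uses the equation only through inequalities such as \eqref{pucci}. The same is true of the boundary estimates of Sirakov \cite{Si}. One of these, the {\it boundary quantitative strong maximum principle} (BQSMP), says that $z\ge0$ and $\Mm(D^2z)\le-f\le0$ in $\Omega$ imply
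\begin{equation}\label{bq}
z(x)\ge c\left(\int_\Omega f^\varepsilon\right)^{1/\varepsilon}d(x),\qquad d(x)=\mathrm{dist}(x,\partial\Omega).
\end{equation}
Much effort has gone into sharp forms of the estimates for Pucci's inequalities, see for instance \cite{CTW}, \cite{NT}. Our concern is with what is lost in passing from \eqref{ell} to \eqref{pucci}.

For continuous $A$ a great deal is lost, since \eqref{ell} has only one solution. For measurable $A$ one smooths the coefficients and passes to the limit, by means of the estimates just mentioned. The limits are called {\it good solutions}, and the corresponding limits of harmonic measures are the {\it harmonic measures of $L$} (see Section 2). They are unique if $n\le2$, see \cite{T}. Nadirashvili \cite{N} found an operator and a boundary function for which uniqueness fails when $n\ge3$, and his example was reworked by Safonov \cite{Sa2}.

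The same question arises for the parabolic problem, which we write backward in time,
\begin{equation}\label{par}
u_t+A(x,t):D^2u=0\quad\mbox{in }\R^n\times(0,1),\qquad u(\cdot,1)=g,
\end{equation}
and for the law of the solutions of the It\^o equation
\begin{equation}\label{sde}
dX_t=\sqrt{2A(X_t,t)}\,dW_t .
\end{equation}
Here uniqueness holds if $n=1$, and also if $n=2$ and $A$ does not depend on $t$, see \cite[Section 7.3]{SV}. It fails for $n\ge3$, by \cite{N}. As far as we know, the case of time-dependent coefficients in the plane has remained open; \cite{K3} discusses the known sufficient conditions.\smallskip

We settle that case, and show that in all these dimensions non-uniqueness takes an extreme form. We call a matrix field {\it elementary} if it has finitely many values, all of them symmetric and positive definite, and is locally constant on an open set of full measure. Such a field is uniformly elliptic. In the statements below $\lambda\le\Lambda$ are arbitrary, and the values of $A$ depend only on $n,\lambda,\Lambda$.

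\begin{thm}\label{thm1} (universal elliptic operator) Let $n\ge3$. There is an elementary field $A$ in $\Omega$ with the following property. If $g\in C(\partial\Omega)$ is not the restriction of an affine function, then \eqref{ell} has good solutions $\underline u$, $\overline u$ such that, for some $c>0$,
$$
\underline u+c\,d\ \le\ v\ \le\ \overline u-c\,d\qquad\mbox{in }\Omega,
$$
for every viscosity solution $v\in C(\overline\Omega)$ of \eqref{pucci} with $v=g$ on $\partial\Omega$.
\end{thm}

\begin{cor}\label{cor1} Let $L$ be the operator in Theorem \ref{thm1}, and $x\in\Omega$. Every harmonic measure at $x$ of every operator with ellipticity constants $\lambda,\Lambda$ is a harmonic measure of $L$ at $x$.
\end{cor}

\begin{thm}\label{thm2} (universal parabolic operator) Let $n\ge2$. There is an elementary field $A$ in $\R^n\times(0,1)$ with the following property. If $g$ is bounded, uniformly continuous and not constant, then \eqref{par} has good solutions $\underline u$, $\overline u$ such that
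$$
\underline u(0,0)<v(0,0)<\overline u(0,0)
$$
for every bounded viscosity solution $v\in C(\R^n\times[0,1])$ of
$$
v_t+\Mm(D^2v)\le0\le v_t+\Mp(D^2v),\qquad v(\cdot,1)=g .
$$
\end{thm}

\begin{cor}\label{cor2} (failure of weak uniqueness) Let $n\ge2$. The field $A$ in Theorem~\ref{thm2} can be chosen so that the following holds.

1. For every starting point $(x_0,t_0)\in\R^n\times[0,1)$, equation \eqref{sde} has weak solutions with different laws.

2. Let $Y_t=\int_0^t\sqrt{2B_s}\,dW_s$, where $B$ is any progressively measurable process with values in $\cA(\lambda,\Lambda)$. Then \eqref{sde} has a weak solution such that $X_0=0$ and $X_1$ has the same law as $Y_1$.
\end{cor}

Thus one non-degenerate It\^o equation in the plane has solutions whose laws at time 1 run through all centered Gaussians with covariance between $2\lambda I$ and $2\Lambda I$. Similarly, the harmonic measures of $L$ include the classical one, and also every singular one that occurs for the constants $\lambda,\Lambda$ (for examples of singular measures see \cite{MMS}). By the uniqueness results quoted above, the restrictions on $n$ cannot be relaxed.

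The closest earlier works are \cite{N} and \cite{Sa2}, and the idea of homogenizing on infinitely many scales comes from them. They exhibit two distinct limits. In our theorems one operator serves for all data and for a whole ellipticity class, and the measures in the corollaries are reproduced exactly. We do not use the examples in \cite{N}, \cite{Sa2}, so we also obtain a short new proof of Nadirashvili's theorem. For uniqueness when the set of discontinuities of $A$ is small we refer to \cite{CEF}, \cite{Sa1}.

The proofs have two parts. The first is a layered structure, in the spirit of the laminates of homogenization and convex integration (see \cite{MS}). A fixed portion of it is filled with fixed matrices, and yet it imitates any matrix in a given compact set, provided the remaining portion is suitably filled with matrices from the same set. Upon iteration the remaining portion shrinks to a null set, but keeps control of the solution. The structure comes from an algebraic identity which needs three orthogonal directions of layering, and one of these may be time. This part yields approximate statements. The second part removes the error. A solution of $\Mp(D^2u)=0$ is a subsolution for a larger ellipticity class, with an excess of order $|D^2u|$. By \eqref{bq} this excess produces a gain proportional to $d$, which absorbs all the errors, uniformly in the data.

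The ellipticity ratio of our operators is large, even if $\lambda=\Lambda$. It cannot be close to one, since then $W^{2,p}$-estimates give uniqueness. We do not know the least ratio for which uniqueness can fail.

\section{Preliminaries}

We regard the ellipticity constants as part of the data of an operator. A smooth matrix field is understood to have bounded derivatives of all orders.\smallskip

\noindent{\bf Definition 1.} A {\it regularization} of $A$ is a sequence of smooth fields $A_k$ with the same ellipticity constants, which converges to $A$ locally in measure. A {\it good solution} of \eqref{ell} (resp. \eqref{par}) is a limit, uniform on compact subsets of $\overline\Omega$ (resp. $\R^n\times[0,1]$), of the bounded classical solutions of the same problem with $A$ replaced by a regularization. A {\it harmonic measure} of $L$ at $x$ is a weak limit of the harmonic measures at $x$ of a regularization.\smallskip

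Along a subsequence of any regularization $A_k\to A$ a.e., and the solutions converge, by the Krylov-Safonov estimates and standard barriers. Good solutions are $L^p$-viscosity solutions, see \cite{CCKS}.

We will treat the two theorems together, with the following notation.
\begin{itemize}
\item {\it Elliptic case}: $N=n$, $O=\Omega$, $\Sy$ is the space of symmetric $n\times n$ matrices, $\cD u=D^2u$, and $\varrho$ is the Euclidean distance.
\item {\it Parabolic case}: $N=n+1$, $O=\R^n\times(0,1)$, $\Sy$ is the space of symmetric block matrices $\diag(M,\sigma)$ with $M$ of size $n$ and $\sigma\in\R$, $\cD u=\diag(D^2u,u_t)$, and $\varrho((x,t),(y,s))=\max\{|x-y|,|t-s|^{1/2}\}$.
\end{itemize}
In both cases our hypothesis is $N\ge3$. Balls $P_r=P_r(z)$ and H\"older norms are taken with respect to $\varrho$. We fix $q=n+1$. We denote by $|M|$ the operator norm, so that $|a:M|\le|M|$ if $a\ge0$ and $\tr a=1$. The {\it extremal equation} is
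\begin{equation}\label{ext}
\Mp(D^2u)=0,\qquad\mbox{resp.}\qquad u_t+\Mp(D^2u)=0 .
\end{equation}

We now list the known results we need. The first consists of the Lipschitz bound and the BQSMP, \cite[Theorem 2.3 and Corollary 3.1]{Si}, specialized to linear equations.

\begin{thm}\label{sir} Let $B$ be a smooth field with values in $\cA(\gamma,1/\gamma)$, $f\in L^q(\Omega)$, and let $z\in W^{2,q}(\Omega)$ solve $-B:D^2z=f$ in $\Omega$, $z=0$ on $\partial\Omega$. Then
$$
|z|\le C_1\|f\|_{L^q(\Omega)}\,d,\qquad\mbox{and}\qquad z\ge c_1\left(\int_\Omega f^\varepsilon\right)^{1/\varepsilon}d\quad\mbox{if }f\ge0,
$$
where $\varepsilon,c_1,C_1>0$ depend only on $n$, $\gamma$, $\Omega$.
\end{thm}

Next come solvability and the Evans-Krylov estimate, see \cite{CC}, \cite{K2}, and \cite{W} for the global $W^{2,q}$-regularity.

\begin{thm}\label{ek} In the elliptic case, for each $g\in C(\partial\Omega)$ equation \eqref{ext} has a viscosity solution $u\in C(\overline\Omega)$ with boundary values $g$, and $u\in W^{2,q}(\Omega)$ if $g$ is the restriction of a smooth function. In the parabolic case, for each bounded uniformly continuous $g$ it has a bounded uniformly continuous solution in $\R^n\times(-\infty,1]$ with $u(\cdot,1)=g$. The comparison principle holds for bounded sub- and supersolutions. Each solution in $P_r$ is classical, and for some $\alpha,C>0$ depending on $n,\lambda,\Lambda$,
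$$
r^2\sup_{P_{r/2}}|\cD u|+r^{2+\alpha}[\cD u]_{C^\alpha(P_{r/2})}\le C\sup_{P_r}|u| .
$$
\end{thm}

Subtracting from $u$ an affine function of $x$, we also get
\begin{equation}\label{ek2}
r^\alpha[\cD u]_{C^\alpha(P_{r/2})}\le C\sup_{P_r}|\cD u| .
\end{equation}

In the parabolic case Theorem \ref{sir} is replaced by the following estimates.

\begin{thm}\label{kry} Let $dX_t=\sqrt{2B_t}\,dW_t$, $X_{t_0}=x_0$, where $t_0\in[0,1)$ and $B_t\in\cA(\gamma,1/\gamma)$. Set $\cG f=\E\int_{t_0}^1f(X_t,t)\,dt$.

1. We have $\cG|f|\le C_2\|f\|_{L^q(O)}$, with $C_2=C_2(n,\gamma)$.

2. Let $(x_0,t_0)=(0,0)$ and $B_t=B(X_t,t)$ with $B$ smooth. If $P_r\subset V\Subset O$, then $\cG\chi_{P_r}\ge c\,r^\beta$, with $\beta=\beta(n,\gamma)$ and $c=c(n,\gamma,V)>0$.
\end{thm}

Part 1 is Krylov's estimate \cite[Chapter 2]{K1}. Part 2 follows from the parabolic weak Harnack inequality \cite{KS}, \cite{K2}. Indeed, $\cG\chi_{P_r}=Z(0,0)$, where $Z\ge0$ is the bounded solution of $Z_t+B:D^2Z=-\chi_{P_r}$, $Z(\cdot,1)=0$. Comparison with a rescaled cut-off function gives $Z\ge cr^2$ in $P_{r/2}$, and the weak Harnack inequality gives $Z(0,0)\ge c(\int_VZ^{\varepsilon_0})^{1/\varepsilon_0}$. So we can take $\beta=2+(n+2)/\varepsilon_0$.

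We also recall a standard consequence of part 1, see \cite[Section 2.6]{K1}. Let $A_k$ be measurable fields with values in $\cA(\gamma,1/\gamma)$ which converge to $A$ locally in measure. Then the laws of any weak solutions of the corresponding It\^o equations, with a fixed starting point, form a tight sequence, and each limit point is the law of a weak solution of \eqref{sde}.\smallskip

We end this section with two observations on the extremal equation.

\begin{lem}\label{select} Let $Q\Subset V\Subset O$ be open sets and $\beta>0$. There is $c>0$ such that for each solution of \eqref{ext} in $O$ we can find $P_r\subset V$ with
$$
r^\beta\inf_{P_r}|\cD u|\ge c\,\|\cD u\|_{C^\alpha(Q)} .
$$
\end{lem}

\noindent{\it Proof.} Let $\rho(z)$ be the $\varrho$-distance from $z$ to the complement of $V$, and let $S$ be the maximum of $\rho^\beta|\cD u|$ in $\overline V$. Since $\rho$ is bounded below in a neighborhood of $\overline Q$, \eqref{ek2} gives $\|\cD u\|_{C^\alpha(Q)}\le CS$. We may assume $S>0$. Let $S$ be attained at $z_0$, and $\rho_0=\rho(z_0)$. In $P_{\rho_0/2}(z_0)$ we have $|\cD u|\le2^\beta|\cD u(z_0)|$. By \eqref{ek2} again, $|\cD u|\ge|\cD u(z_0)|/2$ in $P_r(z_0)$, where $r=c'\rho_0$ and $c'>0$ does not depend on $u$. Hence $r^\beta\inf_{P_r}|\cD u|\ge(c')^\beta S/2$.\fin

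For $\kappa>0$ we set
$$
\cK=\{a\in\Sy\,:\,\tr a=1,\ a\ge\kappa I\},\qquad\Phi(M)=\max_{a\in\cK}\,a:M .
$$
The function $\Phi$ is 1-Lipschitz. We fix $\kappa\le1/(3N)$ so small that for each $B\in\cA(\lambda/2,2\Lambda)$ the set $\cK$ contains $B/\tr B$, resp. $\diag(B,1)/(1+\tr B)$. The maximum of $B:M$ over these $B$ is at least $\Mp(M)+\lambda|M|/2$. In the parabolic case \eqref{ext} also implies $|u_t|\le n\Lambda|D^2u|$. Therefore, for some $c_0=c_0(n,\lambda,\Lambda)>0$,
\begin{equation}\label{excess}
\Phi(\cD u)\ge c_0|\cD u|\qquad\mbox{for each solution of \eqref{ext}.}
\end{equation}

\section{Proof of Theorem \ref{thm1}}

The main step is the following local result, which holds in both the elliptic and the parabolic case. It says that a fixed linear operator, modified on a set of arbitrarily small measure, acts like the nonlinear operator $\Phi$.

\begin{thm}\label{local} Let $N\ge3$. There is a finite set $\cF\subset\Sy$ of positive definite matrices of trace one, depending only on $\cK$, such that for each open cube $Q\subset\R^N$ and each $\eta>0$ there is an elementary field $\bA:Q\to\cF$ with the following property.

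For each $H\in C^\alpha(\overline Q;\Sy)$ and each $\delta>0$ there exist a measurable field $\bB:Q\to\cF\cup\cK$ and $w\in C_c^\infty(Q)$ such that $|\{\bB\ne\bA\}|\le\delta$ and
\begin{equation}\label{localest}
\|w\|_{L^\infty(Q)}+\|\bB:(H+\cD w)-\Phi(H)\|_{L^q(Q)}\le\eta\,\|H\|_{C^\alpha(Q)} .
\end{equation}
\end{thm}

We first show how this implies Theorem \ref{thm1} and its corollary. From now on $\gamma\in(0,1)$ is a lower bound for the eigenvalues of the matrices in $\cF\cup\cK$, and our operators are given the ellipticity constants $\gamma,1/\gamma$. Note that $\gamma$ does not depend on $Q$ or $\eta$. We fix disjoint open cubes $Q_j\Subset O$, $j\ge1$, which cover $O$ up to a null set.\medskip

\noindent{\it Proof of Theorem \ref{thm1}.} Let $\varepsilon,c_1,C_1$ be as in Theorem \ref{sir}. By Lemma~\ref{select} with $\beta=n/\varepsilon$ there are constants $K_j$ such that every solution of \eqref{ext} in $\Omega$ satisfies
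\begin{equation}\label{Eell}
E(u):=\sup_jK_j^{-1}\|D^2u\|_{C^\alpha(Q_j)}\le\left(\int_\Omega|D^2u|^\varepsilon\right)^{1/\varepsilon}.
\end{equation}
We define $A$ in $Q_j$ as the field given by Theorem \ref{local} with tolerance
$$
\eta_j=\eta\,2^{-j}K_j^{-1}\min\{1,\inf_{Q_j}d\},\qquad\mbox{where}\quad\eta=\frac{c_0c_1}{2+6C_1}.
$$

\noindent{\it Step 1. Let $u\in W^{2,q}(\Omega)$ be a non-affine solution of \eqref{ext}. There are smooth fields $B$ with values in $\cA(\gamma,1/\gamma)$, arbitrarily close to $A$ in $L^1(\Omega)$, for which the solution of $B:D^2U=0$ in $\Omega$, $U=u$ on $\partial\Omega$, satisfies}
\begin{equation}\label{gain}
U\ge u+\frac{c_0c_1}2E(u)\,d .
\end{equation}

We have $0<E=E(u)<\infty$. Take $J$ so large that $2\|D^2u\|_{L^q(\Omega\setminus G)}\le\eta E$, where $G=Q_1\cup\dots\cup Q_J$. In each of these $J$ cubes we apply Theorem \ref{local} with $H=D^2u$ and a small $\delta$. Outside $G$ we put $\bB=A$ and $w=0$. By the choice of $\eta_j$,
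$$
|w|\le\eta E\,d,\qquad\|\bB:D^2(u+w)-\Phi(D^2u)\|_{L^q(\Omega)}\le2\eta E .
$$
We extend $\bB$ outside $\Omega$ by a matrix from $\cF$, and let $B$ be a mollification of $\bB$. Since $D^2(u+w)\in L^q(\Omega)$, dominated convergence shows that for a sufficiently fine mollification
$$
B:D^2(u+w)=\Phi(D^2u)+e,\qquad\|e\|_{L^q(\Omega)}\le3\eta E .
$$
Clearly $B$ can be made as close to $A$ in $L^1(\Omega)$ as we wish.

Now $U=u+w+z_1+z_2$, where $z_1,z_2$ vanish on $\partial\Omega$ and solve
$$
-B:D^2z_1=\Phi(D^2u),\qquad-B:D^2z_2=e .
$$
By Theorem \ref{sir}, \eqref{excess} and \eqref{Eell} we have $z_1\ge c_0c_1E\,d$ and $|z_2|\le3C_1\eta E\,d$. So $U-u\ge(c_0c_1-\eta-3C_1\eta)E\,d$, which is \eqref{gain}.\smallskip

\noindent{\it Step 2. Conclusion.} Let $u$ solve \eqref{ext} with boundary values $g$. Take smooth $g_k\to g$ uniformly, and the corresponding solutions $u_k\in W^{2,q}(\Omega)$. By Theorem \ref{ek}, $u_k\to u$ uniformly and in $C^2_{\rm loc}(\Omega)$. Since $u$ is not affine, $D^2u\not\equiv0$ in some $Q_j$, and hence $\liminf E(u_k)>0$.

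Step 1, applied to $u_k$ for large $k$, gives fields $B_k$ with $\|B_k-A\|_{L^1}\le1/k$, and solutions $U_k$. The solution of $B_k:D^2U=0$ with boundary values $g$ differs from $U_k$ by at most $\sup|g-g_k|$. Along a subsequence we thus obtain a good solution $\overline u\ge u+c\,d$, with $c>0$. By the comparison principle $v\le u$ for every $v$ as in the theorem. To get $\underline u$ we apply the same result to $-g$, noting that \eqref{pucci} is invariant under $v\mapsto-v$.\fin

\noindent{\it Proof of Corollary \ref{cor1}.} Let $\cH$ be the set of harmonic measures of $L$ at $x$. A diagonal argument shows it is weakly closed. We check that it is convex, by averaging coefficients against Green's functions, a device familiar from mimicking theorems such as \cite{G}.

Let $\omega,\omega'\in\cH$ come from regularizations $A_k,A_k'$. We can assume that both $A_k$ and $A_k'$ equal $I$ in a neighborhood of $\{x\}\cup\partial\Omega$, which depends on $k$. Indeed, for fixed $k$ the solutions with smooth boundary data lie in $W^{2,q}(\Omega)$. So by Theorem \ref{sir} a change of $A_k$ on sets whose measure tends to zero has a vanishing effect on the harmonic measure, in the weak topology.

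Let $\omega_k$ and $G_k$ be the harmonic measure and Green's function of $A_k$ at $x$, so that
$$
\phi(x)=\int_{\partial\Omega}\phi\,d\omega_k-\int_\Omega G_k\,A_k:D^2\phi,\qquad\phi\in W^{2,q}(\Omega),
$$
and define $\omega_k',G_k'$ in the same way. The functions $G_k,G_k'$ are smooth and positive in $\Omega\setminus\{x\}$. Hence
$$
A_k''=\frac{G_kA_k+G_k'A_k'}{G_k+G_k'}
$$
is another regularization of $A$. Adding the two representation formulas, we see that its harmonic measure at $x$ is $(\omega_k+\omega_k')/2$. Thus $(\omega+\omega')/2\in\cH$, and $\cH$ is convex.

Now let $\omega$ be the harmonic measure at $x$ of a smooth field with values in $\cA(\lambda,\Lambda)$. For non-affine $g$, Theorem \ref{thm1} gives
$$
\int g\,d\omega\le\overline u(x)\le\sup_{\omega'\in\cH}\int g\,d\omega' .
$$
For affine $g$ the first and last terms are equal. By the Hahn-Banach theorem $\omega\in\cH$. Since $\cH$ is closed, it also contains all weak limits of such $\omega$.\fin

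We turn to the proof of Theorem \ref{local}. We call a unit vector $\nu\in\R^N$ {\it admissible} if $\nu\otimes\nu\in\Sy$. In the elliptic case this is no restriction. In the parabolic case it means that $\nu$ is a spatial vector or lies on the time axis. Each admissible vector belongs to an orthonormal basis of admissible vectors, and $\Sy$ consists of the matrices which are diagonal in some such basis. We write $a[\nu]=a\nu\cdot\nu$.\smallskip

\noindent{\bf Definition 2.} Let $T$ be a nonempty set. A {\it family} is a map $a:T\to\Sy$ such that $C^{-1}I\le a(\tau)\le CI$ for some $C$ and all $\tau\in T$. It is {\it rigid} if $a/\tr a$ is constant, and {\it tame} if $a/\tr a$ has values in $\cK$. We say that $a$ {\it splits} along an admissible vector $\nu$ into two families $b,c$ if
$$
a=b+c\qquad\mbox{and}\qquad b[\nu]=\theta\,a[\nu]\quad\mbox{on }T,
$$
where $\nu$ and $\theta\in(0,1)$ do not depend on $\tau$. A family is {\it reducible} if finitely many successive splittings turn it into families each of which is rigid or tame.\smallskip

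As we will see, a splitting means that thin layers of $b(\tau)$ and $c(\tau)$, with normal $\nu$ and volume fractions $\theta$ and $1-\theta$, behave like $a(\tau)$. The geometry of the layers is the same for all $\tau$. Observe that reducibility is preserved when a family is multiplied by a scalar function of $\tau$ which lies between two positive constants.

The next lemma is the only place where $N\ge3$ is used.

\begin{lem}\label{alg} If $N\ge3$, every family is reducible.
\end{lem}

We defer its proof to the end of the section. Layers are built by the following standard construction.

\begin{lem}\label{layer} Let $U\subset\R^N$ be bounded and open, $\nu$ be admissible, $\theta\in(0,1)$, $\eta>0$. There exist disjoint open sets $U_0,U_1\subset U$ with $|U_0|=\theta|U|$, $|U_1|=(1-\theta)|U|$, and $\psi\in C_c^\infty(U)$, such that
$$
\|\psi\|_{L^\infty(U)}+\left\|\cD\psi-\big((1-\theta)\chi_{U_0}-\theta\chi_{U_1}\big)\,\nu\otimes\nu\right\|_{L^q(U)}\le\eta .
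$$
\end{lem}

\noindent{\it Proof.} Let $h$ be 1-periodic, equal to $1-\theta$ on $(0,\theta)$ and to $-\theta$ on $(\theta,1)$. It has mean zero, so $h=\varphi''$ for some periodic $\varphi$. Given $m\ge1$ and $s\in[0,1]$, let $U_0$ and $U_1$ be the sets of $z\in U$ for which $mz\cdot\nu+s$ belongs to $(0,\theta)+\mathbb Z$ and to $(\theta,1)+\mathbb Z$. The measure $|U_0|$ is continuous in $s$ and has mean $\theta|U|$. We choose $s=s(m)$ so that $|U_0|=\theta|U|$.

Fix $\zeta\in C_c^\infty(U)$ with $\|1-\zeta\|_{L^q(U)}\le\eta/2$. If $\nu$ is spatial, set
$$
\psi(z)=m^{-2}\zeta(z)\,\varphi(mz\cdot\nu+s).
$$
If $\nu$ lies on the time axis we can assume $z\cdot\nu=t$, and set
$$
\psi(z)=m^{-1}\zeta(z)\,\varphi'(mt+s).
$$
In both cases $\psi=O(1/m)$ and $\cD\psi=\zeta\,h(mz\cdot\nu+s)\,\nu\otimes\nu+O(1/m)$ in $L^\infty$. We take $m$ large, and then mollify $\psi$.\fin

\noindent{\it Proof of Theorem \ref{local}.}

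\noindent{\it Step 1. A tree of matrices.} Take $T=\cK$ and the family $a(\tau)=\tau$. Fix an admissible $\nu$. Along $\nu$, this family splits into the rigid family $b=(\kappa/2)a[\nu]I$ and the family $a-b\ge(\kappa/2)I$. We apply Lemma \ref{alg} to $a-b$. The result is a finite binary tree $\cT_1$ of families, with root $a$. Its leaves are rigid or tame, and at least one of them is rigid. We call the rigid leaves {\it closed} and the others {\it open}.

We divide each family by its trace, and denote by $a_\pi$ the family so obtained at the node $\pi$. At an inner node $\pi$, with children $\pi0$ and $\pi1$, we have
\begin{equation}\label{lam}
\frac{a_\pi}{a_\pi[\nu]}=\theta\,\frac{a_{\pi0}}{a_{\pi0}[\nu]}+(1-\theta)\,\frac{a_{\pi1}}{a_{\pi1}[\nu]}\qquad\mbox{on }\cK,
\end{equation}
where $\nu=\nu_\pi$ and $\theta=\theta_\pi$ do not depend on $\tau$. At a closed leaf $a_\pi$ is a constant matrix. We let $\cF$ be the set of these matrices.

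At an open leaf $\pi$ the family $a_\pi$ maps $\cK$ into $\cK$. So we can attach to $\pi$ a copy of $\cT_1$, in which each $a_{\pi'}$ is replaced by $a_{\pi'}\circ a_\pi$, and the leaves keep their labels. This preserves \eqref{lam}, and the new closed leaves again carry matrices from $\cF$. Attaching such a copy to each open leaf of $\cT_k$ defines $\cT_{k+1}$.

Give the root the weight 1, and divide the weight of each inner node between its children in the proportions $\theta_\pi$ and $1-\theta_\pi$. The open leaves of $\cT_1$ have total weight $\vartheta<1$, and those of $\cT_k$ have total weight $\vartheta^k$.\smallskip

\noindent{\it Step 2. Derivatives along the tree.} Fix $\tau\in\cK$ and $M\in\Sy$, and set $f=\tau:M$. In this step all families are evaluated at $\tau$. We define matrices $M_\pi\in\Sy$, with $M_\pi=M$ at the root, in such a way that
\begin{equation}\label{const}
a_\pi:M_\pi=f\qquad\mbox{at every node.}
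\end{equation}
Given $M_\pi$, we achieve this at the children by setting
$$
M_{\pi i}=M_\pi+y_i\,\nu\otimes\nu,\qquad y_i=\frac{f-a_{\pi i}:M_\pi}{a_{\pi i}[\nu]},\qquad i=0,1 .
$$
Multiply \eqref{lam} by $fI-M_\pi$ and take the trace. Since all three matrices have trace one, we get $0=\theta y_0+(1-\theta)y_1$. So with $\mu_\pi=y_0-y_1$,
\begin{equation}\label{incr}
M_{\pi0}=M_\pi+(1-\theta)\mu_\pi\,\nu\otimes\nu,\qquad M_{\pi1}=M_\pi-\theta\mu_\pi\,\nu\otimes\nu .
\end{equation}
The denominators $a_{\pi i}[\nu]$ are bounded below uniformly in $\tau$. By induction $|\mu_\pi|\le C_\pi|M|$, where $C_\pi$ does not depend on $\tau$ or $M$.\smallskip

\noindent{\it Step 3. The field $\bA$.} Divide $Q$, up to a null set, into finitely many open cubes $Q'$ of $\varrho$-diameter at most $\rho$, where $2\rho^\alpha|Q|^{1/q}\le\eta/2$. Let $l$ be their number. For the inner nodes of $\bigcup_k\cT_k$ choose $\eta_\pi>0$ so that
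$$
\sum_\pi C_\pi\eta_\pi\le\frac{\eta}{2l}.
$$
In each $Q'$ we proceed as follows. To the root we assign the set $Q'$. If $U_\pi$ has been assigned to an inner node $\pi$, we apply Lemma \ref{layer} to $U_\pi,\nu_\pi,\theta_\pi,\eta_\pi$, and obtain sets $U_{\pi0}$, $U_{\pi1}$ and a function $\psi_\pi$. The ratio $|U_\pi|/|Q'|$ is the weight of $\pi$. Hence the sets $U_\pi$ at the closed leaves, which are open and disjoint, cover $Q'$ up to a null set. On each of them we set $\bA=a_\pi\in\cF$. On the remaining null set we give $\bA$ a fixed value from $\cF$. None of these choices involves $H$ or $\delta$.\smallskip

\noindent{\it Step 4. The field $\bB$ and the function $w$.} Given $H$ and $\delta$, take $k$ with $\vartheta^k|Q|\le\delta$. In a cube $Q'$, let $M$ be the value of $H$ at the center, and choose $\tau\in\cK$ with $\tau:M=\Phi(M)$. We set $\bB=a_\pi(\tau)$ in $U_\pi$ for each leaf $\pi$ of $\cT_k$, and
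$$
w=\sum_\pi\mu_\pi\psi_\pi,
$$
where the sum is over the finitely many inner nodes of $\cT_k$. Then $\bB$ has values in $\cF\cup\cK$, and up to a null set it differs from $\bA$ only at the open leaves of $\cT_k$. So $|\{\bB\ne\bA\}|\le\delta$.

Let $\widetilde M$ be the function equal to $M_\pi$ in $U_\pi$, for each leaf $\pi$ of $\cT_k$. By \eqref{const}, $\bB:\widetilde M=\Phi(M)$ a.e. in $Q'$. By \eqref{incr},
$$
\widetilde M=M+\sum_\pi\mu_\pi\big((1-\theta_\pi)\chi_{U_{\pi0}}-\theta_\pi\chi_{U_{\pi1}}\big)\,\nu_\pi\otimes\nu_\pi\qquad\mbox{a.e. in }Q',
$$
the sum being again over the inner nodes. Thus Lemma \ref{layer} gives
$$
\|w\|_{L^\infty(Q')}+\|\bB:(M+\cD w)-\Phi(M)\|_{L^q(Q')}\le\sum_\pi|\mu_\pi|\eta_\pi\le\frac\eta{2l}\sup_Q|H| .
$$
Replacing $M$ by $H$ changes the function in the $L^q$-norm by at most $2\rho^\alpha\|H\|_{C^\alpha(Q)}$ at each point. We sum over the $l$ cubes and obtain \eqref{localest}.\fin

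Only the algebraic lemma is left.\medskip

\noindent{\it Proof of Lemma \ref{alg}.} Suppose $a=\diag(a_1,\dots,a_N)$ in a fixed orthonormal basis $e_1,\dots,e_N$ of admissible vectors. We define the {\it spread} of $a$ as
$$
\max_{i,j}\ \osc_T\,\log(a_i/a_j).
$$

\noindent{\it Step 1. A diagonal family of spread at most 1 is reducible.}

Let $\theta_i\in(0,1)$ and let $\delta>0$ be small. Along $e_i$ we can split off from $a$ the rigid family
$$
a_i\,\diag(\delta,\dots,\delta,1-\theta_i,\delta,\dots,\delta),
$$
where $1-\theta_i$ is in position $i$. In the family which is left the $i$-th entry is $\theta_ia_i$, and the other entries have changed by $O(\delta)$. We do this successively for $i=1,\dots,N$. We obtain $N$ rigid families and a diagonal family $b$, which converges uniformly to $\diag(\theta_1a_1,\dots,\theta_Na_N)$ as $\delta\to0$.

Fix $\tau_0\in T$ and choose the $\theta_i$ so that $\theta_ia_i(\tau_0)$ does not depend on $i$. Then $\theta_ia_i/(\theta_ja_j)\le\exp(1)$ on $T$. So for small $\delta$ all ratios $b_i/b_j$ are at most 3. This gives $b/\tr b\ge I/(3N)\ge\kappa I$, and $b$ is tame.\smallskip

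\noindent{\it Step 2. A diagonal family in which only one entry depends on $\tau$ is reducible.}

We call such families {\it simple}. After reordering the basis, we have $a=\diag(r^2,p_2,\dots,p_N)$, where $r=r(\tau)>0$ and the $p_i$ are constants. The spread of $a$ is $\ell=2\osc_T\log r$. By Step 1 we can assume $\ell>1$. For small $\delta>0$ the family $a$ splits along $e_2$, with $\theta=1/2$, into
\begin{align*}
b&=\diag\big(r^2-\delta,\ p_2/2,\ \delta r,\dots,\delta r\big),\\
c&=\diag\big(\delta,\ p_2/2,\ p_3-\delta r,\dots,p_N-\delta r\big).
\end{align*}
The spread of $c$ tends to zero with $\delta$, so $c$ is reducible by Step 1. Next,
$$
\frac br=\diag\Big(r-\frac\delta r,\ \frac{p_2}{2r},\ \delta,\dots,\delta\Big)
$$
splits along $e_3$, again with $\theta=1/2$, into
$$
\diag\Big(r-\frac\delta r-\delta,\ \delta,\ \frac\delta2,\dots,\frac\delta2\Big)\qquad\mbox{and}\qquad\diag\Big(\delta,\ \frac{p_2}{2r}-\delta,\ \frac\delta2,\dots,\frac\delta2\Big).
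$$
These two families are simple, and their spreads tend to $\ell/2$ as $\delta\to0$. We fix $\delta$ so small that the spreads are at most $2\ell/3$. By induction on $k$, all simple families of spread at most $(3/2)^k$ are reducible.\smallskip

\noindent{\it Step 3. General families.}

We use the decomposition of Motzkin and Wasow \cite{MW}. For small $m_0>0$ the range of $a-m_0I$ lies in a compact set of positive definite elements of $\Sy$. Covering this set by small cubes of $\Sy$, we see that it is contained in the convex hull of finitely many positive definite elements of $\Sy$. We diagonalize these, and find admissible vectors $\xi_1,\dots,\xi_J$ such that
\begin{equation}\label{mw}
a=m_0I+\sum_{j=1}^Jm_j\,\xi_j\otimes\xi_j,\qquad m_j=m_j(\tau)\ge0 .
\end{equation}

We prove by induction on $J$ that each family of the form \eqref{mw} is reducible. In the induction $m_0$ may depend on $\tau$, with $\inf m_0>0$. If $J=0$ the family is rigid. Otherwise take an admissible $\nu\perp\xi_J$, and $\theta\in(0,1)$ so small that $\theta a[\nu]\le m_0/2$ on $T$. The family
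$$
b=\theta\,a[\nu]\,I+m_J\,\xi_J\otimes\xi_J
$$
satisfies $b[\nu]=\theta a[\nu]$, so $a$ splits along $\nu$ into $b$ and $a-b$. The family $b/a[\nu]$ is simple, and $a-b$ has the form \eqref{mw} with $J-1$ in place of $J$. Hence both $b$ and $a-b$ are reducible.\fin

\section{Proof of Theorem \ref{thm2}}

We now use the parabolic notation. To each $\bB=\diag(B',\sigma)$ in the convex hull of $\cF\cup\cK$ we associate the $n\times n$ matrix $B=B'/\sigma$. Then $\gamma\le\sigma\le1$, $B\in\cA(\gamma,1/\gamma)$, and
\begin{equation}\label{norm}
\phi_t+B:D^2\phi=\sigma^{-1}\,\bB:\cD\phi .
\end{equation}
For a smooth field $B$ with values in $\cA(\gamma,1/\gamma)$, let $X^B$ be the diffusion with this coefficient which starts at $(0,0)$, and let $\cG_B$ be the functional in Theorem~\ref{kry}. Recall that $\E g(X_1^B)$ is the value at $(0,0)$ of the bounded solution of \eqref{par} with coefficient $B$.\medskip

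\noindent{\it Proof of Theorem \ref{thm2}.} By Lemma \ref{select} and part 2 of Theorem \ref{kry}, there are constants $K_j\ge1$ such that
\begin{equation}\label{Epar}
E(u):=\sup_jK_j^{-1}\|\cD u\|_{C^\alpha(Q_j)}\le\cG_B|\cD u|
\end{equation}
for all such $B$ and all solutions of \eqref{ext} in $O$. We let $\bA$ be given in $Q_j$ by Theorem~\ref{local} with tolerance
$$
\eta_j=\eta\,2^{-j}K_j^{-1}\inf_{Q_j}(1-t),\qquad\mbox{where}\quad\eta=\frac{c_0\gamma}{4C_2+4},
$$
and we let $A$ be the associated field of $n\times n$ matrices.\smallskip

\noindent{\it Step 1. Let $u$ solve \eqref{ext} in a neighborhood of $\overline O$, with $u$, $Du$, $\cD u$ bounded in $\overline O$ and $E=E(u)>0$. There are smooth fields $B$ with values in $\cA(\gamma,1/\gamma)$, arbitrarily close to $A$ in $L^1$ on any given bounded set, such that}
\begin{equation}\label{gain2}
\E\,u(X_1^B,1)\ge u(0,0)+\frac{c_0}2E .
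\end{equation}

Note that $E<\infty$, by \eqref{Epar}. Set $G=Q_1\cup\dots\cup Q_J$. By Chebyshev's inequality and Krylov's estimate, for each $R>0$,
$$
\cG_B\chi_{O\setminus G}\le CR^{-2}+C_2\,\big|(O\setminus G)\cap\{|x|<R\}\big|^{1/q}.
$$
Hence we can fix $J$ so that $2\sup|\cD u|\cdot\cG_B\chi_{O\setminus G}\le\eta E$ for all $B$ at once.

We apply Theorem \ref{local} with $H=\cD u$ and a small $\delta$ in $Q_1,\dots,Q_J$, and put $\bB=\bA$, $w=0$ outside $G$. As in the elliptic case we extend $\bB$ by a constant and mollify it, keeping the same name. The function
$$
e=\bB:\cD(u+w)-\Phi(\cD u)
$$
then satisfies $\|e\|_{L^q(G)}\le2\eta E$, while $|e|\le2\sup|\cD u|$ outside $G$. For the associated field $B$ it follows that $\cG_B|e|\le(2C_2+1)\eta E$. In addition $|w|\le\eta E$ and $w(\cdot,1)=0$. By It\^o's formula, \eqref{norm}, \eqref{excess} and \eqref{Epar},
\begin{align*}
\E\,u(X_1^B,1)-u(0,0)&=w(0,0)+\cG_B\big(\sigma^{-1}(\Phi(\cD u)+e)\big)\\
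&\ge-\eta E+c_0\,\cG_B|\cD u|-\gamma^{-1}(2C_2+1)\eta E\ \ge\ \frac{c_0}2E .
\end{align*}

\noindent{\it Step 2. Conclusion.} Let $u$ be the solution of \eqref{ext} with $u(\cdot,1)=g$, and set $u_k(x,t)=u(x,t-1/k)$. By Theorem \ref{ek} and interpolation, each $u_k$ has the bounds required in Step 1. Moreover $u_k\to u$ uniformly, and $\cD u_k\to\cD u$ locally uniformly in $O$. Since $g$ is bounded and not constant, $\cD u\not\equiv0$ in $O$, so $\liminf E(u_k)>0$.

Applying Step 1 to $u_k$ for large $k$, we obtain a regularization $B_k$ of $A$ such that
\begin{equation}\label{final}
\liminf_{k\to\infty}\E\,g(X_1^{B_k})>u(0,0).
\end{equation}
A subsequence yields a good solution with $\overline u(0,0)>u(0,0)$. By comparison $v\le u$ for each $v$ as in the theorem. We get $\underline u$ by considering $-g$.\fin

\noindent{\it Proof of Corollary \ref{cor2}.} We begin with part 2. The laws of the weak solutions of \eqref{sde} which start at $(0,0)$ are the solutions of a martingale problem, so they form a convex set. By the remark after Theorem \ref{kry} this set is weakly compact, and contains the limit points of the laws of $X^{B_k}$ for each regularization $B_k$. Hence the set $\mathcal N$ of the corresponding laws of $X_1$ is convex and weakly compact.

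Let $g\not\equiv0$ be continuous and vanish at infinity, and let $u,u_k$ be as in Step 2 above. By It\^o's formula and the definition of $\Mp$ we have $\E u_k(Y_1,1)\le u_k(0,0)$. Letting $k\to\infty$ and using \eqref{final}, we get
$$
\E\,g(Y_1)\le u(0,0)\le\sup_{\mu\in\mathcal N}\int g\,d\mu .
$$
By the Hahn-Banach theorem the law of $Y_1$ belongs to $\mathcal N$.

For part 1 we let the diffusions start at $(x_0,t_0)$, and take for $u$ one of the functions
$$
|x|^2+2n\Lambda(1-t),\qquad-|x|^2-2n\lambda(1-t).
$$
Both solve \eqref{ext}, with constant $\cD u$. We repeat Step 1 with
$$
E:=(1-t_0)|\cD u|=\cG_B|\cD u|,
$$
using only the cubes which meet $\{t>t_0\}$. For these cubes $\eta_j\|\cD u\|_{C^\alpha(Q_j)}\le\eta2^{-j}E$, so the bounds on $w$ and $e$ are unchanged. The quadratic growth of $u$ causes no difficulty in It\^o's formula or in the passage to the limit, because the fourth moments of the diffusions are uniformly bounded. We thus get \eqref{gain2} with $(x_0,t_0)$ in place of $(0,0)$, and in the limit two weak solutions $X,X'$ of \eqref{sde} such that
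$$
\E|X_1'|^2<|x_0|^2+2n\lambda(1-t_0)\le|x_0|^2+2n\Lambda(1-t_0)<\E|X_1|^2 .
$$
Their laws are different.\fin

\end{document}
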